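\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\bv}{{\bf v}}
\newcommand{\PP}{{\bf P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\cp}{\operatorname{Cap}}
\newcommand{\sub}[2]{\medskip\noindent{\bf #1.} {\sc #2.}\ }

\begin{document}

\begin{center}
{\Large Diffusion-limited aggregation of Brownian discs\\
with a constant drift has dimension two}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
{\it running head}: aggregation of Brownian discs with a drift

\smallskip\noindent
{\it key words}: Brownian hitting distribution, constant drift, diffusion-limited aggregation, growth exponent, instability of fronts

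\smallskip\noindent
{\it AMS Subject classification (2020)}: Primary 60K35, Secondary 60J65, 60J45, 82C24.

\begin{abstract}
Discs are released one after another far upstream, perform planar Brownian motion with a constant drift, and are frozen on first touching those that came before. We prove that for every non-zero drift, however small, the aggregate of $n$ discs almost surely has diameter of order $\sqrt n$, and hence positive density. This establishes, for Brownian particles in the plane, the compactness at large scales observed by Meakin in 1983. It follows that the first hitting distribution of the aggregate, projected along the drift, is asymptotically uniform. The proof rests on an instability of fronts nearly parallel to the drift: a protrusion created at a finite cost keeps increasing its lead, because its influence spreads upstream too slowly to level it.
\end{abstract}

\section{Introduction}

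When planar Brownian motion carries a constant drift, the site at which it first hits a compact set, given that it does so, has a limit law as the starting point recedes upstream. Uchiyama \cite{U1} obtained this law for a disc from the space-time hitting distribution. He showed that for a large drift, or equivalently a large disc, it is close to the law produced by a uniform beam of parallel rays. More general sets are treated in \cite{U2}. In these works the set is given. Here we take up the problem in which the hitting distribution builds the set: each particle is frozen where it first hits the earlier ones.

Without drift this is the diffusion-limited aggregation (DLA) of Witten and Sander \cite{WS}. Its growth exponent is unknown, and the best upper bound for the diameter of $n$ particles in the plane remains Kesten's $n^{2/3}$ \cite{K}; see \cite{LS}, \cite{DJ} for recent work. Meakin \cite{M} added a drift and found by simulation that the aggregate is then fractal only at small scales and compact, that is, of dimension two, at large ones. A renormalization argument \cite{N} predicts the same. The nearest rigorous results concern lattice particles that cannot move against the drift. Bosch and Winter \cite{BW} proved the exponent $1/2$ for particles travelling on isotropic random straight lines. Martineau \cite{Ma} obtained bounds of Kesten's type for directed random walks, and proposed linear growth in both directions as the first step towards a shape theorem. In this paper we prove the predicted compactness for Brownian discs and every non-zero drift. We know of no earlier determination of the growth exponent for a planar aggregate of Brownian particles grown in this way from a seed.

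It is tempting to argue that a large aggregate sees only rays. But rays describe the hitting distribution only on the part that faces the drift. An aggregate of length $l$ might be a needle of width $\sqrt l$, whose flanks are fed by diffusion alone. It would contain about $l^{3/2}$ particles, which is Kesten's exponent again. Such needles, the parabolas of Ivantsov \cite{I}, solve the corresponding deterministic growth equations exactly. We must therefore show that noise destroys every needle of sublinear width. This is an instability of the kind described by Mullins and Sekerka \cite{MS}. It has to be proved without monotonicity, and without any knowledge of the microscopic structure of the aggregate.

We consider the least speed, over all initial clusters, at which a flank advances sideways under a given flux, and show that it is infinite. If it were finite, we could plant a protrusion on a nearly slowest flank and compare the process with the one in which nothing is planted. The protrusion collects extra flux as long as the flank upstream of it is unaffected. If its influence travels upstream slowly, it has time to double its lead. If the influence travels fast, the concentration of particles must be large somewhere along the flank, and this again feeds the protrusion. An event of fixed probability thus raises the speed for an arbitrarily long time, which contradicts minimality.

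\section{Notation and Main Results}

\sub{2.1}{Notation}
Fix $\bv\in\R^2\setminus\{0\}$ and put $v=|\bv|$. The particles move as $B_t-t\bv$, where $B$ is a standard Brownian motion, so that $\bv$ points upstream. We mostly work with the reversed motion $Z_t=B_t+t\bv$. Its law is $P_z$, its Green function is $G$, and its first hitting time of a set $K$ is $\sigma_K$. We write
\[
L=\tfrac12\nabla^2+\bv\cdot\nabla,\qquad L^*=\tfrac12\nabla^2-\bv\cdot\nabla,\qquad U(z,r)=\{z':|z'-z|<r\}.
\]
The words harmonic, subharmonic and superharmonic refer to $L$ unless $L^*$ is named.

Let $K$ be a finite union of closed unit discs. The escape probability $e_K(z)=P_z[\sigma_K=\infty]$ is continuous and subharmonic, vanishes on $K$, and is harmonic off $K$. The equilibrium measure $\mu_K=Le_K$ is carried by $\partial K$ and satisfies $1-e_K=\int G(\cdot,z)\mu_K(dz)$. Put
\[
\cp(K)=\mu_K(\R^2),\qquad \omega_K=\mu_K/\cp(K).
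\]
Then $\omega_K$ is the hitting distribution of $K$ for a particle coming from infinity upstream (see the Appendix).

A {\it cluster} is a finite set $A$ of points, called {\it centres}, whose mutual distances are at least 1 and whose skeleton $\Gamma(A)$ is connected. The skeleton consists of $A$ and all unit segments joining two centres. For a finite set $A$ we put $K(A)=\bigcup_{z\in A}\bar U(z,1)$. The {\it aggregate} is the Markov chain of clusters with $\A_1=\{0\}$ in which $\A_{n+1}$ is obtained by adding to $\A_n$ a point of law $\omega_{K(\A_n)}$. Thus $\A_n$ is the set of centres of $n$ discs of diameter 1, each frozen on first contact.

The letters $c,C$ denote positive constants depending only on $v$, whose values may change from place to place.

\sub{2.2}{The Hitting Distribution of a Disc}
The law of the first step is known. The following is contained in \cite[Section 7.2]{U1}. We quote it for comparison, and it is not used in the proofs.

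\medskip\noindent{\bf Theorem A.} {\it Condition the particle started at $t\bv$ to hit the unit disc first at time $t$. As $t\to\infty$ the angle $\theta$ between the hitting site and $\bv$ has a limit density, proportional to
\[
e^{-v\cos\theta}\sum_{n\in\mathbb Z}\frac{{\rm K}_0(v)}{{\rm K}_n(v)}\cos n\theta ,
\]
where ${\rm K}_n$ is the modified Bessel function. As $v\to\infty$ the projection of this law along $\bv$ converges weakly to the uniform law on a diameter.}

\sub{2.3}{Growth of the Aggregate}

\begin{Thm}\label{main}
For every $\bv\ne0$ there are constants $c,C$ such that for all $n$,
\[
\PP\big[\A_n\not\subset U(0,C\sqrt n\,)\big]\le Ce^{-c\sqrt n}.
\]
\end{Thm}

Since the discs do not overlap, the Borel--Cantelli lemma and a comparison of areas give the next result.

\begin{Cor}\label{cor}
Almost surely, for all large $n$, the orthogonal projection of $K(\A_n)$ on any line has length between $c\sqrt n$ and $C\sqrt n$. Moreover, for all large $r$ the infinite aggregate has at least $cr^2$ centres in $U(0,r)$.
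\end{Cor}

The picture of uniform rays in Theorem A holds for the aggregate itself, at any fixed drift. Let $I_n$ be the orthogonal projection of $K_n=K(\A_n)$ on a line perpendicular to $\bv$. Let $p_n$ be this projection followed by an affine map of $I_n$ onto $[0,1]$.

\begin{Thm}\label{rays}
Almost surely, as $n\to\infty$,
\[
\cp(K_n)=v|I_n|\,(1+O(n^{-1/4})),\qquad \sup_z\omega_{K_n}(\bar U(z,1))=O(n^{-1/2}),
\]
and $\int f\circ p_n\,d\omega_{K_n}=\int_0^1f(y)dy+O(n^{-1/4})$ for every Lipschitz function $f$.
\end{Thm}

\noindent{\sc Remark 1.} By scaling, discs of diameter $d$ with drift $\bv$ behave as discs of diameter 1 with drift $d\bv$. The proof gives no information on how $C$ depends on $v$, and we do not prove that a limit shape exists. Planarity is used in an essential way, and higher dimensions are not treated.

\medskip
Section 3 collects basic estimates. In Section 4 we define the lateral speed, state that it is infinite (Theorem \ref{inf}), and deduce the theorems above. Section 5 bounds the escape probability along a flank, and Section 6 bounds the speed at which a perturbation moves upstream. Theorem \ref{inf} is proved in Section 7. The Appendix identifies $\omega_K$ as a hitting distribution.

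\section{Basic Estimates}

From now on $0<\e\le(v\wedge1)/100$, and the coordinates $z=(x,y)$ are rotated so that $\bv=(b,\e)$ with $b>0$. A horizontal flank then faces the drift at a small angle. The constants $c,C$ do not depend on $\e$. The components $X,Y$ of $Z$ are independent. We have
\begin{equation}\label{exp}
Le^{-vx}\le-\tfrac13v^2e^{-vx},\qquad Le^{-vx+vy/2}\le0,
\end{equation}
and the same holds for $L^*$ with the signs of the exponents reversed.

For a cluster $A$ we put
\[
u=e_{K(A)}/2\e,\qquad \mu=Lu .
\]
Let $(A_t)$ be the jump process in which a new centre is born in $dz$ at rate $\mu_t(dz)$, where $u_t$ and $\mu_t$ belong to $A_t$. If $A_0=\{0\}$, its jump chain is the aggregate. Note that $u_t$ decreases with $t$. Each new centre is at distance 1 from an older one, its {\it parent}.

\sub{3.1}{Local Rates}
Put $Q=(0,5)\times(\frac12,5)$ and $Q'=[\frac1{10},4]\times[\frac35,4]$.

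\begin{Lem}\label{loc}
{\rm(i)} For $r\le1$ and all $z$, $\ \mu(\bar U(z,r))\le C\sup_{U(z,r+1/4)}u$.

{\rm(ii)} If $z\in A$, then $\sup_{z+Q'}u\le C\mu(z+Q)$. This remains true if $x$ and $y$ are exchanged in $Q$ and $Q'$.
\end{Lem}

\begin{proof}
For (i), integrate $\mu=Lu$ against a cutoff function. For (ii) let $z=0$, and let $\bar u$ be the harmonic function in $Q$ with boundary values $u$. Then $u=\bar u-G_Q\mu$, where $G_Q$ is the Green function of $Q$. On the disc $U((\frac14,\frac34),\frac1{10})\subset Q'$ we have $u=0$. Hence the integral of $\bar u$ over this disc is at most $C\mu(Q)$. Now apply Harnack's inequality to $\bar u\ge u$.
\end{proof}

Let $A_0=\{0\}$ and $|{\bf e}|\le1$. By (i), the sum $\sum_{z\in A_t}e^{{\bf e}\cdot z}$ grows on average at a rate at most $C/\e$ times itself, so its mean is at most $e^{Ct/\e}$. Hence there is no explosion, and for some $V$ depending only on $v$,
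\begin{equation}\label{V}
\PP[A_t\not\subset U(0,Vt/\e)]\le4e^{-t}.
\end{equation}

\sub{3.2}{Estimates in a Quadrant}
Put
\[
\eta(y)=\frac{1-e^{-2\e y}}{2\e},\quad m(x,y)=(1-e^{-vx})\,y,\quad m_{\xi,h}(x,y)=m(x-\xi-1,y-h-1).
\]
The function $m$ is subharmonic in the first quadrant. Suppose $A$ has no centre with $x\ge\xi$ and $y>h$. Then $K(A)$ misses the quadrant $\{x>\xi+1,\ y>h+1\}$, and the probability of never leaving this quadrant gives, on its closure,
\begin{equation}\label{low}
u\ge(1-e^{-2b(x-\xi-1)})\,\eta(y-h-1);\qquad u\ge\tfrac12m_{\xi,h}\ \text{ if }\ y-h-1\le\tfrac1{2\e}.
\end{equation}
By the maximum principle, a point where $u>g\ge0$ lies in an unbounded component of $\{u>g\}$. Together with the next lemma, this serves in place of a parabolic Harnack inequality.

\begin{Lem}\label{hit}
For each $\Theta\ge4$ there is $c(\Theta)>0$ such that the following holds for all $\rho\le1/\e$ that are large in terms of $\Theta$ and $v$. Let $z=(x,y)$ with $x>0$ and $0<y\le\rho$, and let $\frac32\rho^2\le\bar x-x\le\Theta\rho^2$. Let $S$ be either

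{\rm(a)} the segment $[\bar x-\rho^2,\bar x+\rho^2]\times\{0\}$, or

{\rm(b)} a curve in $[\bar x-\rho^2,\bar x+\rho^2]\times[\bar y-\rho,\bar y+\rho]$ joining $(\bar x,\bar y)$ to the boundary of this rectangle, where $\frac54\rho\le\bar y\le3\rho$.

\noindent Then with $P_z$-probability at least $c(\Theta)m(z)/\rho$ the process $Z$ hits $S$ no later than it leaves $(0,\bar x+2\rho^2)\times(0,5\rho)$.
\end{Lem}

\begin{proof}
With probability at least $c(x\wedge1)$ the process $X_t$ stays positive and within $\rho^2/100$ of $x+bt$ up to time $(\Theta+2)\rho^2/b$. (If $x<1$, first let it reach 1 before 0 within unit time.) The process $Y_{\rho^2t}/\rho$ is a Brownian motion with drift $\e\rho\in[0,1]$. With probability at least $cy/\rho$ it stays in $(0,5)$ up to time $1/8b$ and is then in $[1,2]$. After that it follows a prescribed tube of fixed width and bounded slope with probability bounded below.

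In case (a) we let $Y$ first reach 0 when $X$ is near $\bar x$. In case (b), $S$ crosses the upper or lower half of the rectangle vertically, or the left or right half horizontally. We choose the tube so that $Z$ crosses the same half in the other direction. Then $Z$ meets $S$.
\end{proof}

\begin{Lem}\label{desc}
Suppose $A$ has no centre with $x\ge0$, $y>h$. Let $x(z)\ge C$, $y(z)\ge h$ and $u(z)\le g$, where $C\le g\le1/100\e$. Then there is a curve from $z$ to $K(A)$, meeting $K(A)$ only at its end, which lies in $U(z,Cg^2)$ and on which $u\le5g$ and $x\ge x(z)-C$.
\end{Lem}

\begin{proof}
With suitable constants, each of the following events has $P_z$-probability at least $4/5$: the martingale $u(Z_{t\wedge\sigma_{K(A)}})$ never exceeds $5g$; $X$ never drops by $C/2$; $Y$ rises by $30g$ before time $C'g^2$; and $Z$ stays in $U(z,Cg^2)$ up to that time. Take a path belonging to all four. When it has risen by $30g$, it is at a point where $u\ge\frac12\eta(29g)>5g$, by (\ref{low}). So it has hit $K(A)$ before.
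\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{rays}}

\sub{4.1}{The Lateral Speed}
Call $(A,\xi)$ {\it proper} if the cluster $A$ has a centre with $x\ge\xi$ and a centre with $x\le\xi-1/\e$. This property persists as $A$ grows. Put
\[
H^\xi=\max\{y:(x,y)\in A,\ x\ge\xi\},
\]
and call a centre attaining the maximum a {\it corner}. For $a\ge\frac12$, $R\ge2$ and $\xi\le\xi'\le\infty$ we introduce the following condition.

\medskip\noindent
$\CC(a,R;\xi,\xi')$: {\it some corner has $x\le\xi'$, and
\[
u\ge a\,m_{\xi,H^\xi}\quad\text{on}\quad[\xi+1,\xi'+R]\times[H^\xi+1,H^\xi+R].
\]}%
It says that the flank receives a flux of at least $a$ wherever the corner may be. Define the {\it gain} $\G_t$ to be $H^\xi_t-H^\xi_0$ if the condition holds throughout $[0,t]$, and $+\infty$ otherwise. The gain is non-negative and additive over consecutive time intervals, and it increases with $a$ and $R$.

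Call $(a,\phi)$ {\it admissible} if there are $R$, $\e_0>0$ and $\kappa>0$ such that
\[
\PP[\G_t<\phi t]\le\kappa^{-1}e^{-\kappa t}
\]
for all $t$, all $\e\le\e_0$, all proper $(A_0,\xi)$ and all $\xi'$. Let $\Phi(a)$ be the supremum of the $\phi$ for which $(a,\phi)$ is admissible.

\begin{Lem}\label{block}
{\rm(i)} Suppose that for some $T,R,\e_0$, $k<\infty$ and $\phi'>\phi$ we have $\EE[\G_T\wedge k]\ge\phi'T$ for all $\e\le\e_0$, all proper $(A_0,\xi)$ and all $\xi'$. Then $(a,\phi)$ is admissible.

{\rm(ii)} $\Phi(a)\ge2c_0a$ for a constant $c_0>0$.
\end{Lem}

\begin{proof}
For (i), apply Azuma's inequality to the truncated gains over the intervals $[iT,(i+1)T]$. For (ii), while the condition holds there is a corner $z$ with $u(z+(2,2))\ge ca$. By Lemma \ref{loc}(ii), $H^\xi$ then jumps by at least $\frac12$ at rate at least $ca$. So $2\G_t$ dominates a Poisson variable of mean $cat$.
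\end{proof}

\begin{Thm}\label{inf}
$\Phi(\frac12)=\infty$.
\end{Thm}

\sub{4.2}{Deduction of Theorems \ref{main} and \ref{rays} from Theorem \ref{inf}}
We need a quantitative form of the approximation by rays. In the next lemma alone the coordinates are such that $\bv=(v,0)$.

\begin{Lem}\label{shadow}
Let $A$ be a cluster with $K=K(A)\subset U(0,r)$, and let $I$ be the projection of $K$ on the $y$-axis. For bounded Lipschitz $f$,
\[
\Big|\int f(y)\,d\mu_K-v\int_If(y)dy\Big|\le C\sqrt r\,\big(\|f\|_\infty+\cp(K)\operatorname{Lip}f\big).
\]
\end{Lem}

\begin{proof}
Let $q(y)=P_{(-r,y)}[\sigma_K<\infty]$. Let $Y^*$ be the maximum of $|Y_t-y|$ up to the last time at which $X_t\le r$. Its mean is at most $C\sqrt r$. If $Y^*<\operatorname{dist}(y,\partial I)$, then $Z$ hits the connected set $K$ exactly when $y\in I$. Hence $\int|q-{\bf 1}_I|dy\le C\sqrt r$.

On the other hand $q(y)=\int G((-r,y),z)\mu_K(dz)$. For $z\in K$ the measure $vG((-r,y),z)dy$ is a mixture of normal laws with mean $y(z)$ and variance $t$, where $t$ has the probability density $v(2\pi t)^{-1/2}\exp\{-(x(z)+r-vt)^2/2t\}$. The mean of $t$ is at most $Cr$. So $v\int fq\,dy$ differs from $\int f\,d\mu_K$ by at most $C\sqrt r\cp(K)\operatorname{Lip}f$.
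\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\phi=2(V/v+1)$. By Theorem \ref{inf}, $(\frac12,\phi)$ is admissible. Take the corresponding $R,\e_0$ and fix $\e\le\e_0\wedge1/2R$. In this proof constants may depend on $\e$. Let $A_0=\{0\}$, $\xi=1/\e$ and $\xi'=\infty$.

If $z$ is a rightmost centre, then $u(z+(2,2))\ge c$. By Lemma \ref{loc}(ii) the largest abscissa therefore jumps by at least $\frac12$ at a rate bounded below. So the time $\tau$ at which $(A_t,\xi)$ becomes proper has an exponential tail. From then on $\CC(\frac12,R;\xi,\infty)$ always holds, by (\ref{low}). Fix a small $\alpha>0$. Outside an event of probability $Ce^{-ct}$ we have $\tau\le\alpha t$, $A_t\subset U(0,Vt/\e)$ and
\[
H^\xi_t\ge\phi(1-\alpha)t-V\alpha t/\e\ge(V/v+1)t .
\]
Let $z$ be a corner, and let $z_\parallel,z_\perp$ be its components along and across $\bv$. Then
\[
y(z)=(\e z_\parallel+bz_\perp)/v\le Vt/v+|z_\perp| ,
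\]
so $|z_\perp|\ge t$. By Lemma \ref{shadow} with $f=1$ and (\ref{V}), the capacity is then at least $vt-C\sqrt t$ throughout $[t,2t]$, outside another such event. Thus, with probability at least $1-Ce^{-ct}$, the cluster $A_{2t}$ has at least $c't^2$ centres and lies in $U(0,2Vt/\e)$. Take $t=\sqrt{n/c'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rays}]
By Theorem \ref{main} and Corollary \ref{cor} we may apply Lemma \ref{shadow} with $r=C\sqrt n$ and $|I_n|\ge c\sqrt n$. This gives the first and last assertions. The second follows from the first and Lemma \ref{loc}(i).
\end{proof}

\section{Estimates of the Escape Probability along a Flank}

In Sections 5 and 6 we fix $M\ge1$, allow the constants to depend on $M$, and take $\e$ small. We assume that the initial cluster satisfies
\begin{equation}\label{H}
\begin{gathered}
0\in A_0,\qquad A_0\cap\{x\ge0,\,y>0\}=\emptyset,\\
A_0\cap\{x\le-1/\e\}\ne\emptyset,\qquad \mu_0(Q)\le M.
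\end{gathered}
\end{equation}
Write $\Gamma=\Gamma(A_0)$. A point at distance at least 1 from $A_0$ is called {\it free}. All later centres are free, and $u_t$ vanishes at points that are not. A free point is at distance at least $\sqrt3/2$ from $\Gamma$. Hence
\begin{equation}\label{seg}
\text{a segment of length less than $\sqrt3$ with free ends does not meet $\Gamma$.}
\end{equation}
Also, $\Gamma$ misses the open first quadrant. Indeed, an edge meeting it would run from $\{x<0<y\}$ to $\{y\le0<x\}$ and would pass within $\frac12$ of the centre 0, which is impossible.

\sub{5.1}{Upper Bound above a Parabola}

\begin{Lem}\label{par}
$u_0\le C(1+y)$ on $\{x>0,\ y\ge\sqrt x\}$.
\end{Lem}

\begin{proof}
First consider the points $(r^2,r)$, $r\ge0$, of the parabola $\mathcal P$. For $r\le2$ they lie in $\bar U(0,1)\cup Q'$, and $u_0\le C$ there by Lemma \ref{loc}(ii). For bounded $r\ge2$ use Harnack's inequality, and for $r\ge1/\e$ use $u_0\le1/2\e$. For the remaining $r$, apply Lemma \ref{hit}(b) in the quadrant $(1,\infty)^2$, with $\rho=r/2$ and a curve from $(r^2,r)$ on which $u_0>\frac12u_0(r^2,r)$. This gives $C\ge u_0(2,2)\ge c\,u_0(r^2,r)/r$.

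Let $\Omega$ be the component of $\{x>-1/\e\}\setminus(\Gamma\cup\mathcal P)$ containing $\{x>0,\,y>\sqrt x\}$. Since $\Gamma$ joins 0 to the line $x=-1/\e$, the two sides of $\mathcal P$ lie in different components. So $\Omega$ misses $\{x>0,\,0<y<\sqrt x\}$.

Fix a smooth non-decreasing function $k(y)$ equal to $\frac12$ for $y\le\frac12$ and to $y$ for $y\ge1$. Then $L(\eta\circ k)$ is bounded and vanishes unless $\frac12<y<1$, and the points of $\Omega$ in that strip have $x<1$. By (\ref{exp}), $F=\eta(k(y))+C'e^{-vx}$ is superharmonic in $\Omega$ for large $C'$. We have $u_0\le CF$ on $\partial\Omega$. Along almost every path of $Z$, $F$ tends to $1/2\e\ge u_0$. Optional stopping gives $u_0\le CF$ in $\Omega$.
\end{proof}

\sub{5.2}{Chambers}
If $x>0$ and $\Gamma$ meets the vertical line at $x$, let $\Sigma(x)$ be the open vertical half-line above the highest point of intersection. For $x'<x''$ the {\it chamber} $D(x',x'')$ is the component of the complement of $\Gamma\cup\Sigma(x')\cup\Sigma(x'')$ that contains $(x',x'')\times(0,\infty)$.

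Since $\Gamma$ is connected, its outer face on the Riemann sphere is simply connected. The half-lines $\Sigma(x)$ are disjoint arcs from the boundary of this face to $\infty$, and they cut it into sectors. Thus $D(x',x'')$ borders $\Sigma(x')$ only on its right side and $\Sigma(x'')$ only on its left side. For $x'<x<x''$ it is the disjoint union of $D(x',x)$, $\Sigma(x)$ and $D(x,x'')$. For $h>0$ the set
\[
D_h(x',x'')=D(x',x'')\setminus\big((x',x'')\times(h,\infty)\big)
\]
is bounded. It may contain fjords that reach far outside the strip $x'<x<x''$. By the maximum principle, a subharmonic function is bounded on it by its values on $\Gamma$, on the lid $[x',x'']\times\{h\}$, and on the parts of $\Sigma(x')$ and $\Sigma(x'')$ below the lid.

\begin{Lem}\label{encl}
Let $\mathcal R$ be the graph of a continuous function on an interval $[0,x'']$ which vanishes at $0$ and is positive elsewhere. Let $\pi$ be a curve in $\{x>x'\}$ from the right end of $\mathcal R$ to $\Gamma$. If $F$ is continuous and subharmonic in the plane and $0<x\le x'$, then $F\le\max_{\mathcal R\cup\pi\cup\Gamma}F$ on the part of $\Sigma(x)$ below $\mathcal R$.
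\end{Lem}

\begin{proof}
Close $\mathcal R\cup\pi$ by a path in $\Gamma$. The vertical ray going up from the point in question meets this closed curve only once, where it crosses $\mathcal R$. So the point has winding number $\pm1$ and lies in a bounded component of the complement of the curve.
\end{proof}

\begin{Lem}\label{cel}
If $C\le r\le\e^{-3/4}$, then $\Gamma$ reaches beyond $x=r^2$, and
\[
u_0\le Cr\,\big(1\wedge e^{Cr^2-vx+vy/2}\big)\quad\text{on }D_r(1,r^2).
\]
\end{Lem}

\begin{proof}
Let $\mathcal R$ be the arc of $\mathcal P$ ending at $(4r^2,2r)$. Take the curve given by Lemma \ref{desc} from this point, with $g=Cr$, and extend it to the centre of the disc on which it lands. The resulting curve $\pi$ lies in $\{x>r^2\}$. The set $\mathcal R\cup\pi$ lies in $U(0,Cr^2)$, and $u_0\le Cr$ on it. Apply Lemma \ref{encl} to $u_0$ and to $u_0-Cre^{Cr^2-vx+vy/2}$. With Lemma \ref{par} this gives the bound on $\Sigma(x)\cap\{y\le r\}$ for $0<x\le r^2$, and hence on $D_r(1,r^2)$.
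\end{proof}

We put $x_\infty=\e^{-3/2}$.

\section{Propagation of a Perturbation}

\sub{6.1}{The Coupling}
Fix a large integer $s_0$ and numbers $t_*\in(0,1)$, $\lambda\ge1$ and $T\ge1$. In this section $o(1)$ refers to $\e\to0$ with all other parameters fixed, uniformly in $A_0$.

We run two processes from $A_0$. The process $A'_t$ is the ordinary one, with $u'_t$ and $\mu'_t$. The process $A_t$ is {\it boosted}, and we write $H_t=H^0(A_t)$. Let $\zeta_t$ be the highest centre of $A_t$ with $0\le x\le6s_0$, the leftmost one in case of a tie. The birth rate $\mu_t$ is multiplied by $\lambda$ on $\zeta_t+Q$, and centres born there are called boosted. The boost ends at the first time $\theta_0$ at which $H_t\ge s_0/2$, or $s_0$ boosted centres have been born, or $t=t_*$. By the likelihood ratio formula for jump processes,
\begin{equation}\label{RN}
\text{the law of $(A_t)$ is at most $\lambda^{s_0}$ times the law of $(A'_t)$.}
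\end{equation}
We couple the processes so that common births occur at the minimum of the two rates. A centre belonging to only one of them is a {\it discrepancy}, and $\Delta_t$ is the set of these. Apart from boosted centres, discrepancies are born at rate at most $|\mu_t-\mu'_t|$. Let $\tau(x)$ be the first time at which $D(x,x_\infty)$ contains a discrepancy.

Put $w=|u-u'|$. In an open set where $K(A)$ and $K(A')$ coincide, both $(u-u')_+$ and $(u-u')_-$ are subharmonic, so that $|\mu-\mu'|\le Lw$ there. Everywhere we have $Lw\ge-(\mu+\mu')$, because $w=2(u\vee u')-u-u'$. Hence
\begin{equation}\label{kato}
|\mu-\mu'|\le Lw+2\,{\bf 1}_{K(\Delta)}\,(\mu+\mu').
\end{equation}
This is a form of Kato's inequality. We combine it with exponential weights, the usual device for finite speed of propagation in particle systems. For directed walks the spread of information was estimated by other means in \cite[Section 3]{Ma}.

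\begin{Lem}\label{far}
With probability $1-o(1)$ the following holds for all $t\le T$. Every discrepancy has $x\le x_\infty/2$, and both the supremum and the integral of $w_t$ over $\{x\ge x_\infty-1\}$ are at most $\e$.
\end{Lem}

\begin{proof}
Let $W_t=\sum_{z\in\Delta_t}e^{vx(z)}$. At infinity $w=O(e^{-\bv\cdot z-v|z|})$, so we may integrate (\ref{kato}) against $e^{vx}$. By (\ref{exp}) and Lemma \ref{loc}(i),
\[
\int e^{vx}\,d|\mu_t-\mu'_t|+\frac{v^2}3\int w_te^{vx}dz\le\frac C\e W_t .
\]
The boosted centres contribute at most $s_0e^{7vs_0}$ to $W$. So $\EE W_T\le s_0e^{7vs_0}e^{CT/\e}$, and $W_T\le e^{vx_\infty/2}$ with probability $1-o(1)$. This gives the assertions on the discrepancies and on the integral. For the supremum use $w_t(z)\le P_z[\sigma_{K(\Delta_t)}<\infty]/2\e$.
\end{proof}

\sub{6.2}{Speed of Propagation}
In the next three lemmas $r\ge C$ is fixed as $\e\to0$. The first says that a perturbation crosses a chamber at a speed controlled by the size of $u$ and $u'$ in that chamber alone.

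\begin{Lem}\label{speed}
There is $c_1>0$ with the following property. Let $8s_0\le x'<x''\le r^2$, $d=x''-x'\ge30$, $3\le h\le r$, $g\ge1$ and $t'\le T$. The probability that {\rm(a)}, {\rm(b)} and {\rm(c)} all hold is at most $Cr^3e^{-vd/4}+o(1)$.

{\rm(a)} $t'<\tau(x')$, and $u_{t'}+u'_{t'}\le g$ on $D_h(x',x'')$.

{\rm(b)} $\tau(x'')\le T\wedge(t'+c_1d/g)$.

{\rm(c)} Before time $\tau(x'')$ neither cluster has a centre with $x\ge0$, $y>h-3$.
\end{Lem}

\begin{proof}
Let $x_*=(x'+x'')/2$ and $D=D(x'+3,x_\infty)$. Define
\[
\psi=\begin{cases}
1\wedge e^{v(x-x_*)-v(y-h)/2}&\text{on }(x'+3,x_\infty)\times(h,\infty),\\
1\wedge e^{v(x-x_*)}&\text{on }D_h(x'+3,x_*),\\
1&\text{on the rest of }D,
\end{cases}
\]
and $\psi=0$ off $D$. Locally in $D$, $\psi$ is a minimum of $L^*$-superharmonic functions and $\log\psi$ is $2v$-Lipschitz. Let $\tilde\psi$ be the convolution of $\psi$ with a fixed smooth probability density supported in $U(0,\frac14)$. Put
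\[
\Pi=\{z\in D(x',x'+6):|x-x'-3|\le2\}.
\]

If $z$ is free, $z\notin\Pi$ and $x(z)<x_\infty-1$, then $U(z,\frac12)$ misses $\partial D$. Hence $L^*\tilde\psi(z)\le0$.

Next let $z,z'$ be free, with $|z-z'|\le1$, $z'\notin\Pi$ and $x(z)\le x_\infty/2$. The $\frac14$-neighbourhood of the segment $[z,z']$ misses $\Gamma$ and $\Sigma(x_\infty)$. It misses $\Sigma(x'+3)$ as well, since otherwise $z'\in\Pi$. Therefore $\tilde\psi(z')\le C\tilde\psi(z)$.

Within distance $\frac12$ of the free points of $\Pi$ we have $\psi\le Ce^{-vd/2-v(y-h)_+/2}$. By Lemmas \ref{par} and \ref{cel} we also have there $u_0\le C(r+y_+)$, and $u_0\le Cre^{Cr^2+vy/2}$ for $y\le0$. Since $u,u'\le u_0$, Lemma \ref{loc}(i), applied to discs of radius $\frac14$, gives
\[
\int_\Pi w\,|L^*\tilde\psi|\,dz+2\int_\Pi\tilde\psi\,d(\mu+\mu')\le Cr^3e^{-vd/2}.
\]

Now work on the event (a), and let $W_t=\sum_{z\in\Delta_t}\tilde\psi(z)$. Stop at time $\tau(x_*+1)\wedge T$, or earlier if the height bound in (c) or the conclusion of Lemma \ref{far} fails. Unless we have stopped already, $W_{t'}=0$. Before stopping, a discrepancy $z$ with $\tilde\psi(z)>0$ lies in $D(x'+2,x_*+2)$. By (\ref{seg}) and the height bound, the free points of $U(z,\frac54)$ then lie in $D_h(x',x'')$. So $(\mu_t+\mu'_t)(\bar U(z,1))\le Cg$. Boosted centres have $\tilde\psi=0$. Integrating (\ref{kato}) against $\tilde\psi$, we see that $W$ grows on average at a rate at most
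\[
\int\tilde\psi\,d|\mu_t-\mu'_t|\le C'gW_t+Cr^3e^{-vd/2}+C\e .
\]
Put $c_1=v/4C'$. By Gronwall's inequality, the mean of the stopped process at time $t'+c_1d/g$ is at most $Cr^3e^{-vd/4}+o(1)$. On the other hand, suppose (b), (c) and the conclusion of Lemma \ref{far} hold. Then the stopping occurs at $\tau(x_*+1)\le t'+c_1d/g$, and the discrepancy born at that time has $\tilde\psi=1$. Markov's inequality completes the proof.
\end{proof}

\begin{Lem}\label{close}
On the event of Lemma \ref{far}, let $t\le T$, $t<\tau(x^0)$, $3\le x^0+2<x'<x''\le r^2$ and $h>0$. Then
\[
w_t\le\e+Cre^{vh/2-v(x'-x^0)}\quad\text{on }D_h(x',x'').
\]
\end{Lem}

\begin{proof}
By (\ref{seg}), $K(A_t)$ and $K(A'_t)$ coincide in $D(x^0+2,x_\infty-1)$. So $w_t$ is bounded and subharmonic in this chamber, which $Z$ leaves almost surely. It vanishes on $\Gamma$, is at most $\e$ on the right side, and is at most $u_0\le C(r+y_+)$ on the left side. By (\ref{exp}),
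\[
w_t\le\e+Cre^{-v(x-x^0)}(1+e^{vy/2})
\]
in the chamber. Now apply the maximum principle in $D_h(x',x'')$.
\end{proof}

\begin{Lem}\label{chain}
The probability that $D_{r-2}(8s_0,r^2-2)\cap U(0,r^2)$ contains a sequence of $n$ centres of $A_t\setminus A_0$, each a parent of the next, is at most $r^4(Crt)^n/n!$.
\end{Lem}

\begin{proof}
There is no boost in this set. By (\ref{seg}) and Lemmas \ref{loc}(i) and \ref{cel}, births within distance 1 of any of its free points occur at rate at most $Cr$. The total rate in the set is therefore at most $Cr^5$. Integrating over the $n$ ordered birth times bounds the expected number of sequences.
\end{proof}

\section{Proof of Theorem \ref{inf}}

Suppose $\Phi(\frac12)<\infty$. By Lemma \ref{block}(ii), $\Phi(a)-c_0a$ has a finite infimum over $a\ge\frac12$. Given $\delta\in(0,1)$, choose $a$ at which the infimum is attained up to $\delta$, and put $\phi=\Phi(a)$. Then
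\begin{equation}\label{mono}
\Phi(a+\beta')\ge\phi+c_0\beta'-\delta\qquad(\beta'\ge0).
\end{equation}
Both $a$ and $\phi$ are bounded independently of $\delta$. Fix $M$, independent of $\delta$, with $M\ge a$ and $M\ge60(\phi+1)$. Unless otherwise stated, $\G$ refers to $\CC(a,R;\xi,\xi')$.

We shall raise the speed $\phi$ by a local modification, as van den Berg and Kesten \cite{BK} did to obtain strict inequalities in first-passage percolation. Here a single modification produces a gain proportional to the time available.

\begin{Prop}\label{bump}
If $\delta$ is small in terms of $v$ and $M$, then for all $h_0\ge1$ and $t_1\in(0,1)$ there is $p_1>0$ such that the following holds when $T$ is large, then $R$ is large, and then $\e$ is small. Suppose that $A_0$ satisfies {\rm(\ref{H})}, that $(A_0,\xi)$ is proper, $\xi\le0\le\xi'$ and $H_0^\xi=0$, and that for the ordinary process
\begin{equation}\label{slow}
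\PP\big[H^0_{t_1}\le\tfrac14,\ \ H^0_t\le h_0+(\phi+\delta)t\ \text{ for all }t\le T/4\big]\ge\tfrac14 .
\end{equation}
Then
\begin{equation}\label{fast}
\PP\big[\G_t\ge\phi t+4\delta^2T\ \text{ for some }t\le T/4\big]\ge p_1 .
\end{equation}
\end{Prop}

\sub{7.1}{Deduction of Theorem \ref{inf} from Proposition \ref{bump}}
Fix such a $\delta\le\frac1{80}$. We claim that there is $p>0$ such that, for $T$ large, then $R$ large, and then $\e$ small,
\begin{equation}\label{claim}
\PP[\G_T>(\phi+\delta^2)T]\ge p
\end{equation}
for all proper $(A_0,\xi)$ and all $\xi'$. This suffices. Indeed, put $\alpha=p\delta^2/4$. Since $(a,\phi-\alpha)$ is admissible, (\ref{claim}) gives
\[
\EE[\G_T\wedge(\phi+\delta^2)T]\ge(\phi+2\alpha)T
\]
for large $T$. By Lemma \ref{block}(i), $(a,\phi+\alpha)$ is then admissible, contrary to $\phi=\Phi(a)$.

To prove (\ref{claim}) we may suppose that $\mathcal S=\{\G_T\le(\phi+\delta^2)T\}$ has probability at least $\frac9{10}$. Write $H=H^\xi$ and
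\[
\chi(t)=(H_{t+\ell}-H_t)/\ell-\phi\qquad(0\le t\le T-\ell).
\]
Since $(a,\phi-\delta^2)$ is admissible, we can fix $\ell\ge1$, independent of $T$, so that $\EE[\chi_-(t);\mathcal S]\le2\delta^2$. On $\mathcal S$ we have $\int\chi\le\delta^2T+\phi\ell$. Hence $\EE[\int\chi_+;\mathcal S]\le4\delta^2T$ for large $T$.

Let $t_0$ be independent and uniform on $[0,T/2]$, and let $z_t$ be the leftmost corner. Put $h_0=20M\ell$ and $t_1=1/80M$. For each of the following properties, the probability that $\mathcal S$ occurs and the property fails is at most $\frac1{10}$.
\begin{itemize}
\item[(1)] $\int_{t_0}^{t_0+t}\chi_+\le\delta t$ for all $t\le T/4$.
\item[(2)] $H_{t_0+\ell}-H_{t_0}\le h_0$.
\item[(3)] $H_{t_0+t_1}-H_{t_0}\le\frac14$.
\item[(4)] $\mu_{t_0}(z_{t_0}+Q)\le M$.
\end{itemize}
For (1), the one-sided maximal inequality of F. Riesz gives the bound $8\delta$. For (2) and (3), on $\mathcal S$ the average of $H_{t_0+l}-H_{t_0}$ over $t_0$ is at most $2Ml$. For (4), each birth in $z_t+Q$ raises $H$ by at least $\frac12$. So the mean of $\int\mu_t(z_t+Q)dt$, taken until $H-H_0$ exceeds $(\phi+1)T$, is at most $3(\phi+1)T$.

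Thus for some deterministic $t_0$, the event $\mathcal S$ and (1)--(4) hold together with probability at least $\frac12$. Since $H$ increases, (1) and (2) imply
\[
H_{t_0+t}\le H_{t_0+\ell}+\int_{t_0}^{t_0+t}(\chi+\phi)\le H_{t_0}+h_0+(\phi+\delta)t\qquad(t\le T/4).
\]
Consequently, with probability at least $\frac14$ the cluster $A_{t_0}$, translated so that $z_{t_0}=0$, satisfies all the hypotheses of Proposition \ref{bump}. So with probability at least $p_1/4$ the gain from time $t_0$ on reaches the level in (\ref{fast}), at a stopping time $t_0+\theta\le3T/4$.

Consider the two remaining intervals $[0,t_0]$ and $[t_0+\theta,T]$. On each, the gain is at least $\phi$ times the length minus $\delta^2T$, except with a probability that tends to 0 as $T\to\infty$. This is trivial for lengths below $\delta^2T/\phi$, and follows from the admissibility of $(a,\phi-\delta^2)$ otherwise. Adding the three gains proves (\ref{claim}) with $p=\frac1{10}\wedge\frac{p_1}8$. \qed

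\sub{7.2}{Proof of Proposition \ref{bump}}
We use the coupling of Section 6. Thus $A_t$ is boosted and $H_t=H^0(A_t)$. Put
\[
f(t)=h_0+(\phi+\delta)t,\qquad \Lambda_t=H_t-f(t).
\]
We call $\Lambda_t$ the {\it lead}. It decreases continuously between its upward jumps.

\medskip
{\it Step 1. Constants.} The following constants depend only on $v$ and $M$. Let $C_1$ be such that $2u_0\le C_1r$ on $D_r(1,r^2)$, as in Lemma \ref{cel}. Put
\[
c_2=c(8)/16,\qquad N=1\vee\frac4{c_0c_2}.
\]
Take an integer $J\ge4$ with $4N/J\le\frac1{4M}\wedge\frac{c_1}{55M}$. Take $\Xi$ large, as required in Steps 2 and 6. Put
\[
\beta=\tfrac12c(\Xi J^2),\qquad c_3=\frac{c_1}{6C_1MN}\wedge\frac1{4MJ},\qquad \gamma=\frac1{8J}\wedge\frac{c_0\beta c_3}8 .
\]
We require
\[
\delta<\tfrac14,\qquad \delta<(1\wedge\tfrac14c_0)(\beta\wedge c_2\gamma),\qquad 32N\delta^2\le\gamma .
\]
By (\ref{mono}), the two pairs
\begin{equation}\label{pairs}
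(a+\beta',\ \phi+\delta+\tfrac12c_0\beta'),\qquad\beta'\in\{c_2\gamma,\beta\},
\end{equation}
are admissible. Let $R_1$ be a value of $R$ that serves for both. After this we choose, in order, $s_0$ large, $t_*\le t_1$ small, $\lambda$ large, $T$ large, $R$ large and $\e$ small.

Let $s_k=2^ks_0$, and let $k_*$ be the largest $k$ with $Ns_k\le T/4$. For a scale $s=s_k$ with $k<k_*$ put
\[
r=3MNs,\qquad \rho=s/J,\qquad x_j=2s^2+j\rho^2\quad(0\le j\le2J^2),
\]
so that the $x_j$ run from $2s^2$ to $4s^2$.

\medskip
{\it Step 2. The good event.} We impose the following conditions, where (E2)--(E4) are required at every scale $s$.
\begin{itemize}
\item[(E1)] The process $A'$ lies in the event of (\ref{slow}), and the conclusion of Lemma \ref{far} holds.
\item[(E2)] The event of Lemma \ref{speed} does not occur for any integer $t'\le2Ns$ when $(x',x'',h,g)$ is one of
\[
(\tfrac12s^2,s^2,s,C_1s),\quad(s^2,2s^2,r,C_1r),\quad(x_j,x_{j+1},f(t')+2\rho,55M\rho).
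\]
\item[(E3)] The event of Lemma \ref{chain} does not occur with $\sqrt{2\Xi}\,s$ in place of $r$, with $t=2Ns$ and $n=\lfloor\Xi s^2/10\rfloor$.
\item[(E4)] For both values of $\beta'$, all $j$ and all $0\le t<t^+\le2Ns$: if $A$ satisfies $\CC(a+\beta',R_1;0,x_j)$ on $[t,t^+)$, then
\[
\Lambda_{t^+-}-\Lambda_t\ge\tfrac12c_0\beta'(t^+-t)-\sqrt s .
\]
\item[(E5)] Up to time $\theta_0$, all centres of $A$ born in $[4,s_0^2]\times(0,s_0]$ are boosted.
\end{itemize}
We take $\Xi$ so large that the quantity $Crt$ of Lemma \ref{chain}, which here equals $2CN\sqrt{2\Xi}\,s^2$, is at most $n/e^2$. Then (E3) fails with probability at most $Cs^4e^{-n}$. For (E4), note that the boost has ended by time 1. Apply the admissibility of (\ref{pairs}) between all pairs of positive integer times. Intervals shorter than $c\sqrt s$ need no estimate, and rounding to integers costs a bounded amount.

Thus (E2)--(E4) fail at scale $s$ with probability at most $C's^{4}e^{-c'\sqrt s}+o(1)$, where $c',C'$ do not depend on $s_0$ or $T$. Choose $s_0$ so that the first term, summed over all scales, is at most $\frac1{32}$. By Lemmas \ref{loc}(i) and \ref{cel} we can then choose $t_*$ so that (E5) fails with probability at most $\frac1{32}$. Step 3 discards one more event of probability at most $\frac1{32}$. The remaining {\it good event} has probability at least $\frac18$.

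We shall show that on the good event the boosted process lies in the event of (\ref{fast}). By (\ref{RN}) this proves the proposition with $p_1=\lambda^{-s_0}/8$, which does not depend on $T$.

For the abscissae $x^0$ used below, (E1) has the following consequence when $t\le T/4$:
\begin{equation}\label{clean}
\text{if $t<\tau(x^0)$, every centre of $A_t$ with $x>x^0$, $y>0$ belongs to $A'_t$.}
\end{equation}
Such a centre has $y\le f(t)$, and $y\le\frac14$ if $t\le t_1$.

\medskip
{\it Step 3. Planting the protrusion.} Before $\theta_0$ neither cluster has a centre with $x\ge0$, $y\ge s_0/2$. So the first case of (E2), with $s=s_0$ and $t'=0$, gives $\theta_0<\tau(s_0^2)$.

By (E5) and induction, the $i$-th boosted centre has $x\le4+5i\le6s_0$. It therefore raises $y(\zeta_t)$ by at least $\frac12$. By (E5) and (\ref{clean}), $H_t\le y(\zeta_t)+\frac14$ for $t<\theta_0$. Hence $u_t(\zeta_t+(2,2))\ge c$ by (\ref{low}), and boosted centres are born at rate at least $c\lambda$ by Lemma \ref{loc}(ii).

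We discard the event that this rate is at least $c\lambda$ throughout $[0,t_*)$ and yet fewer than $s_0$ boosted centres are born. Its probability is at most $\frac1{32}$ for large $\lambda$. On the good event we then have $H_{\theta_0}\ge s_0/2$, and so $\Lambda_{\theta_0}\ge\gamma s_0$.

\medskip
{\it Step 4. The flux available to the protrusion.} Suppose that the good event occurs but that $A$ is not in the event of (\ref{fast}). Then for all $t\le T/4$ the condition $\CC(a,R;\xi,\xi')$ holds and $0\le H_t\le H^\xi_t\le MT$. Write $m_t=m_{0,H_t}$. We claim that
\begin{equation}\label{exc}
u_t-(a-\delta)m_t\ge0\quad\text{on}\quad\mathcal B_t=[1,R^{1/3}]\times[H_t+1,H_t+R^{1/3}].
\end{equation}
Extend $\mathcal B_t$ to the right as far as $x=R$. On the top side of this long rectangle the condition gives $u_t\ge(a-\delta/2)m_t$ when $R$ is large. On the left and bottom sides $m_t=0$. Let $q(z)$ be the probability that $Z$ leaves through the right side. As the height of the rectangle is less than $R^{1/3}$, we have $q\le Ce^{-cR^{1/3}}$ for $x\le R/2$. The function $e^{\bv\cdot z}q$ solves $\nabla^2F=v^2F$ and extends by odd reflection across the three sides on which it vanishes. Interior derivative estimates therefore give $q\le Ce^{-cR^{1/3}}m_t$ on $\mathcal B_t$. Since $m_t$ is subharmonic, optional stopping yields
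\[
u_t\ge(a-\delta/2)(m_t-R^{1/3}q),
\]
which proves (\ref{exc}).

We call the function in (\ref{exc}) the {\it excess}. It is superharmonic in $\mathcal B_t$. So if it is at least $g$ on a set $S$ as in Lemma \ref{hit}, taken in the quadrant with vertex $(1,H_t+1)$, then it is at least $c(\Theta)gm_t/\rho$ at the points $z$ of that lemma.

\medskip
{\it Step 5. Doubling the lead when the perturbation is slow.} For $k\ge1$ let $\theta_k$ be the first time $t\ge\theta_0$ with $\Lambda_t\ge\gamma s_k$. We prove by induction that
\begin{equation}\label{ind}
\theta_k\le Ns_k\quad\text{and}\quad\theta_k<\tau(s_k^2)\qquad(k\le k_*).
\end{equation}
The case $k=0$ is Step 3. Assume (\ref{ind}) for some $k<k_*$, and put $s=s_k$ and $t^+=(\theta_k+Ns)\wedge\tau(4s^2)$. It suffices to show that $\theta_{k+1}<t^+$. Suppose not, so that
\begin{equation}\label{cap}
\Lambda_t<2\gamma s\qquad(\theta_k\le t<t^+).
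\end{equation}

Let $t<t^+$ be a time with $\Lambda_t\ge\gamma s/2$. By (\ref{clean}) no centre with $x>4s^2$ lies above $f(t)$. So the corners for $H_t$ have $x\le4s^2$. Also, by (\ref{low}), the excess is at least $\gamma s/8$ on the segment $[6s^2,8s^2]\times\{H_t+1\}$, where $m_t=0$. Lemma \ref{hit}(a), with $s$ in place of $\rho$ and $\Theta=8$, shows that $\CC(a+c_2\gamma,R_1;0,4s^2)$ holds at time $t$.

Since $\Lambda_{\theta_k}\ge\gamma s$, it follows from (E4) that the lead cannot fall to $\gamma s/2$ before $t^+$. Hence
\[
\Lambda_{t^+-}\ge\gamma s+\tfrac12c_0c_2\gamma\,(t^+-\theta_k)-\sqrt s .
\]
If $t^+=\theta_k+Ns$, this contradicts (\ref{cap}). We are left with the case $t^+=\tau(4s^2)<\theta_k+Ns$.

\medskip
{\it Step 6. Doubling the lead when the perturbation is fast.} Before $t^+$ neither cluster has a centre with $x\ge0$, $y>r-3$. The second case of (E2), at time $\lfloor\theta_k\rfloor$, therefore gives $\tau(2s^2)>\theta_k-1+2c_3s$. By the pigeonhole principle there is $j$ with $\tau(x_{j+4})-\tau(x_j)\le3N\rho/J$. Let $t'$ be the largest integer less than $\tau(x_j)$. Then
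\begin{equation}\label{quick}
t'\ge\theta_k+c_3s,\qquad \tau(x_{j+4})\le t'+4N\rho/J .
\end{equation}
Since $0<\Lambda_t<2\gamma s\le\rho/4$ on $[\theta_k,t^+)$,
\begin{equation}\label{level}
|H_t-f(t')|\le\rho/2\qquad\text{if }\theta_k\le t<t^+\text{ and }|t-t'|\le\rho/4M .
\end{equation}
Put $h=f(t')+2\rho$ and $x^+=\Xi s^2$, and consider the segment $\mathcal T=[x_{j+2},x^+]\times\{h\}$. We distinguish two cases.

\smallskip
{\it Case 1: $u_{t'}>5M\rho$ at a point of $\mathcal T$.} From this point there is a curve $S$, reaching the boundary of the rectangle in Lemma \ref{hit}(b), on which $u_{t'}>5M\rho$. Let $t'-c_3s\le t<t'$. Then $u_t\ge u_{t'}$, and $m_t\le\frac72\rho$ on $S$ by (\ref{level}). So the excess at time $t$ is at least $\rho$ on $S$. By (\ref{clean}) the corners have $x\le x_j$. Lemma \ref{hit}(b), with $\Theta=\Xi J^2$, shows that $\CC(a+\beta,R_1;0,x_j)$ holds at time $t$. By (E4),
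\[
\Lambda_{t'-}\ge\tfrac12c_0\beta c_3s-\sqrt s>2\gamma s,
\]
which contradicts (\ref{cap}).

\smallskip
{\it Case 2: $u_{t'}\le5M\rho$ on $\mathcal T$.} We show that the perturbation cannot then have moved as fast as (\ref{quick}) says. Lemma \ref{desc} gives a curve from $(x^+,h)$ to $K(A_{t'})$ on which $u_{t'}\le25M\rho$. For large $\Xi$ it stays within $x^+/10$ of its starting point. Extend it to the centre of the disc on which it lands, and then from parent to parent until $A_0$ is reached. On this extension $u_{t'}=0$.

By (\ref{seg}), the first $\lfloor x^+/10\rfloor$ centres met outside $A_0$ lie in $D_h(\frac12x^+,\frac32x^+)\cap U(0,2x^+)$. For large $\Xi$ this set is contained in the one in (E3). So there are fewer than $\lfloor x^+/10\rfloor$ such centres. We obtain a curve $\pi$ from $(x^+,h)$ to $\Gamma$ which lies in $\{x>4s^2\}$.

Let $\mathcal R$ follow the parabola $\mathcal P$ to $(4,2)$, then a segment to $(s^2,h)$, and then the horizontal line to $(x^+,h)$. On its part with $x\le x_{j+2}$ we have $u_{t'}\le u_0\le Cs$, by Lemmas \ref{par} and \ref{cel}. Hence the subharmonic function
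\[
u_{t'}-Cs\,e^{-v(x-x_{j+2})}
\]
is at most $25M\rho$ on $\mathcal R\cup\pi\cup\Gamma$. By Lemma \ref{encl} and the maximum principle, $u_{t'}\le25M\rho+1$ on $D_h(x_{j+3},x_{j+4})$. Lemma \ref{close} with $x^0=x_j$ gives $w_{t'}\le1$ there, because $h\le r$ is small compared with $\rho^2$.

So (a) of Lemma \ref{speed} holds with $(x',x'',g)=(x_{j+3},x_{j+4},55M\rho)$. By (\ref{quick}), (\ref{level}) and the choice of $J$, so do (b) and (c). This contradicts the third case of (E2).

\smallskip
The induction is complete. At time $t=\theta_{k_*}\le T/4$ we therefore have
\[
\G_t\ge H_t\ge\phi t+\gamma s_{k_*}\ge\phi t+\gamma T/8N\ge\phi t+4\delta^2T,
\]
contrary to the supposition made in Step 4. This proves Proposition \ref{bump}, and with it Theorem \ref{inf}. \qed

\section{Appendix}

We verify that $\omega_K$ is the hitting distribution from infinity upstream. The Green function of $Z$ is
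\[
G(\zeta,z)=\pi^{-1}e^{\bv\cdot(z-\zeta)}\,{\rm K}_0(v|z-\zeta|).
\]
So $G(\zeta,r\bv)/G(0,r\bv)\to1$ as $r\to\infty$, uniformly for $\zeta\in K$. Let $\nu_r$ be the defective law of the site at which a particle started at $r\bv$ first hits $K$. The particle motion is dual to $Z$, and Hunt's switching identity \cite[Chapter VI]{BG} states that
\[
\int G(\zeta,z)\,\nu_r(dz)=E_\zeta\big[G(Z_{\sigma_K},r\bv);\,\sigma_K<\infty\big].
\]
After division by $G(0,r\bv)$ the right side converges uniformly to $1-e_K(\zeta)$. Applying $-L$, we find that $\nu_r/G(0,r\bv)\to\mu_K$ weakly. Hence $\nu_r/\nu_r(K)\to\omega_K$.

\end{document}
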